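# Isospectral metrics on SU(2)-manifolds and on sphere bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact manifold of dimension at least seven with an effective action of $\mathrm{SU}(2)$ carries pairs of isospectral metrics which are not locally isometric. The same holds for sphere bundles with fibre dimension at least two, and for real, complex and quaternionic projective bundles, over every base of sufficiently large dimension. For $S^3$-bundles, dimension four suffices. The metrics admit no isometric action of a two-torus. In the bundle case, or if the action has a free orbit, their isometry groups are finite. The examples include all 28 homotopy seven-spheres. The construction is an analogue of Sunada's method for the noncompact group $\mathrm{SL}_n$, acting on points and on hyperplanes.

## Introduction

Which manifolds carry different Riemannian metrics with the same Laplace spectrum? For manifolds with a rich fundamental group, Sunada's theorem [Su] supplies many examples, all of them locally isometric. Much less is known if the manifold is simply connected, or if the metrics are required to differ locally; see [MR] for a recent survey. The two general constructions in the literature both start from a compact group.

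- The torus method produced the first simply connected examples [Sch1]. In Gordon's version for nonfree actions it gave isospectral metrics on $S^{n\ge8}$ [Go], and in Schueth's hands pairs on $S^5$ and families on $S^7$ [Sch2]. The metrics are invariant under a torus $T$ of dimension at least two. In the applications to spheres the manifold must admit further symmetries commuting with $T$, for instance an action of $\mathrm{SU}(2)\times T^2$. Szabó's metrics on spheres [Sz] are obtained differently, but are also highly symmetric.
- Sutton's generalization of Sunada's method [Sut] compares quotients by two subgroups of a compact Lie group which have the same dimension data. Such pairs of connected subgroups are rare; see [AYY].

This paper introduces a third construction, in which the group is not compact and does not act isometrically.

First, we prove a general isospectrality theorem (Theorem 1.6). As in [Sch2], we change a metric by tilting a horizontal distribution. There the tilt is by Killing fields of a torus action. Here it is by projective vector fields on a sphere or a projective space. Replacing the tilt by its projective dual does not change the spectrum, provided that two conditions on the mean curvature of the fibres hold. The intertwining operator multiplies the spherical harmonics of degrees $0,1,2,3,\dots$ by $+1,+1,-1,-1,\dots$.

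Second, we show that *every compact manifold of dimension at least seven with an effective $\mathrm{SU}(2)$-action carries isospectral metrics whose scalar curvatures have different minima* (Theorem 3.3). No further symmetry and no hypothesis on the topology is needed. In particular, this applies to every such manifold on which a compact simple Lie group of rank at least two acts nontrivially. Most actions of $\mathrm{SO}(3)$ are covered as well.

Third, we prove the same for sphere bundles and projective bundles over an arbitrary compact base of sufficiently large dimension (Theorem 3.4). Here no group action on the total space is assumed.

In both theorems the isometry groups of the two metrics have dimension at most one, and they are finite except for one type of principal orbit. So these pairs cannot come from the torus method, and, not being locally isometric, they cannot come from Sunada's theorem.

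We should say what is not achieved. Our theorems start in dimension seven, and they give pairs but no continuous families. They do not decide whether $S^2$ carries isospectral metrics, or whether the round sphere is determined by its spectrum beyond the dimensions $n\le6$ treated by Tanno [Ta].

Section 1 contains the isospectrality theorem. In Section 2 we compute the scalar curvature and the Killing fields of the metrics involved. Section 3 contains the main results, which rest on a local construction carried out in Section 4. In Section 5 we specialize to standard and exotic spheres.

## §1 Isospectrality via projective duality

**1.1 Conventions.** Throughout, $M$ is a compact connected smooth manifold, possibly with boundary, and functions are real valued. If $\partial M\neq\emptyset$, *isospectral* means both Dirichlet and Neumann isospectral. We write $E_g(u)=\int_M|du|_g^2\,dvol_g$.

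Suppose a linear bijection of $H^1(M)$ maps $H^1_0(M)$ onto itself and carries the $L^2$-norm and the energy of $g$ to those of $g'$. Then $g$ and $g'$ are isospectral by the min-max principle. This is also how isospectrality is proved in [Sch2].

**1.2 Notation.** By a *model fibre* we mean one of the following manifolds $F$:

(a) the sphere $S^m$, or the projective space $\mathbb KP^m$ with $\mathbb K\in\{\mathbb R,\mathbb C,\mathbb H\}$, where $m\ge2$;

(b) the quotient of $S^3\subset\mathbb C^2$ by a finite group of complex scalars.

We always regard $S^3$ and $\mathbb RP^3$ as being of type (b).

In each case $F$ is the quotient of a unit sphere $S^{N-1}$ by a group $\Gamma$ of unit scalars. We give $F$ the submersion metric $g_F$, and denote by $\Delta$ its nonnegative Laplacian and by $\mathfrak k$ its Lie algebra of Killing fields. The symbols $\operatorname{grad}$ and $\operatorname{Hess}$ always refer to $F$.

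The $\Gamma$-orbits are totally geodesic. Hence the eigenspaces of $\Delta$ are the spaces $\mathcal H_\ell$ of $\Gamma$-invariant spherical harmonics of degree $\ell$, with eigenvalues $\ell(\ell+N-2)$. Let $\nu=2N$ be the eigenvalue on $\mathcal H_2$. Define an orthogonal involution $U$ of $L^2(F)$ by
$$U=(-1)^{\lfloor \ell/2\rfloor}\quad\text{on }\mathcal H_\ell .$$
For $f\in\mathcal H_2$ put
$$P_fu=\langle\operatorname{grad}f,\operatorname{grad}u\rangle-\tfrac\nu2 fu .$$

**1.3 Lemma.** *The operator $U$ preserves all Sobolev norms defined by $\Delta$. It commutes with the isometries and the Killing fields of $F$, and $UP_f=-P_fU$ for all $f\in\mathcal H_2$.*

*Proof.* Since $U$ is a function of $\Delta$, only the last statement needs proof.

If $u\in\mathcal H_\ell$, then $fu$ is a homogeneous polynomial of degree $\ell+2$. So it has components only in degrees $j\le\ell+2$ with $j\equiv\ell \bmod 2$. Multiplication by $f$ is symmetric, so the components with $j<\ell-2$ vanish. Thus
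$$f\mathcal H_\ell\subset\mathcal H_{\ell-2}\oplus\mathcal H_\ell\oplus\mathcal H_{\ell+2}.$$
The product rule gives $P_f=-\frac12[\Delta,f]$, and the commutator has no component from $\mathcal H_\ell$ to $\mathcal H_\ell$. Therefore $P_f\mathcal H_\ell\subset\mathcal H_{\ell-2}\oplus\mathcal H_{\ell+2}$. On these two spaces $U$ has the sign opposite to its sign on $\mathcal H_\ell$. ∎

**1.4 Notation and Remarks.**

(i) An *$F$-tube* in $(M,g_0)$ is an open subset $B\times F$ of the interior of $M$, with $B$ an open ball, on which $g_0=h+g_F$ for some metric $h$ on $B$. We write $\{e_i\}$ for an orthonormal frame of $(B,h)$ and $\nabla$ for the Levi-Civita connection of $h$.

(ii) An *extension of $U$* is an orthogonal involution $\mathcal U$ of $L^2(M,g_0)$ which preserves $H^1(M)$, $H^1_0(M)$ and $E_{g_0}$, and which acts fibrewise as $U$ on the tube:
$$(\mathcal Uu)|_{B\times F}=(1\otimes U)(u|_{B\times F}).$$

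(iii) Let $\kappa$ and $\varphi$ be compactly supported 1-forms on $B$ with values in $\mathfrak k$ and in $\mathcal H_2$, respectively. Put
$$\lambda^\pm=\kappa\pm\operatorname{grad}\varphi .$$
These are 1-forms on $B$ with values in the vector fields on $F$. Define metrics $g^\pm$ on $M$ by $g^\pm=g_0$ outside the tube, and on the tube by
$$g^\pm(V+X,V+X)=h(V,V)+|X+\lambda^\pm(V)|_{g_F}^2,\qquad V\in TB,\ X\in TF .$$
For each of them the projection $B\times F\to(B,h)$ is a Riemannian submersion with fibres $(F,g_F)$. The horizontal lift of $V$ is $\hat V^\pm=V-\lambda^\pm(V)$. Both metrics have the same volume element as $g_0$.

(iv) Write $\kappa_i=\kappa(e_i)$ and $\varphi_i=\varphi(e_i)$. We call $(\kappa,\varphi)$ *admissible* if the following conditions hold:

- **(A1)** the function $c:=\sum_i\varphi_i^2$ is constant on each fibre;
- **(A2)** $\sum_i\big((\nabla_{e_i}\varphi)(e_i)-\kappa_i\varphi_i\big)=0$.

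Here $\kappa_i\varphi_i$ is the derivative of the function $\varphi_i$ along the Killing field $\kappa_i$.

**1.5 Lemma.** *If $(\kappa,\varphi)$ is admissible, the vector fields $Y^\pm=\sum_i\varphi_i\,\hat e_i^\pm$ are divergence free.*

*Proof.* We may compute with the product volume element. We have
$$Y^\pm=\sum_i\varphi_ie_i-\sum_i\varphi_i\kappa_i\mp\tfrac12\operatorname{grad}c .$$
The last term vanishes by (A1). Since Killing fields are divergence free, the divergence of the other two terms is the left side of (A2). ∎

**1.6 Theorem.** *Let $(M,g_0)$ contain an $F$-tube for which $U$ has an extension $\mathcal U$. Then for every admissible pair $(\kappa,\varphi)$, the metrics $g^+$ and $g^-$ are isospectral.*

*Proof.* On the tube,
$$|du|^2_{g^\pm}=\sum_i(\hat e_i^\pm u)^2+|\operatorname{grad}u|^2 .$$
Introduce the operators
$$D_i^\pm=e_i-\kappa_i\mp P_{\varphi_i}=\hat e_i^\pm\pm\tfrac\nu2\varphi_i .$$
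For smooth $u$,
$$\sum_i(D_i^\pm u)^2=\sum_i(\hat e_i^\pm u)^2\pm\tfrac\nu2\,Y^\pm(u^2)+\tfrac{\nu^2}4\,c\,u^2 .$$
The field $Y^\pm$ has compact support in the tube and is divergence free, so the middle term integrates to zero. Hence
$$E_{g^\pm}(u)=E_{g_0}(u)+\int_{B\times F}\Big(\sum_i(D_i^\pm u)^2-\sum_i(e_iu)^2-\tfrac{\nu^2}4\,c\,u^2\Big)\,dvol_{g_0}.\tag{1}$$
By density, (1) holds for all $u\in H^1(M)$.

On the tube, $\mathcal U$ is an isometry of $L^2$ of each fibre. It commutes with the $e_i$ and, by (A1), with multiplication by $c$. Lemma 1.3 gives $D_i^-\,\mathcal U=\mathcal U\,D_i^+$ there. Since $\mathcal U$ also preserves $E_{g_0}$, formula (1) yields
$$E_{g^-}(\mathcal Uu)=E_{g^+}(u).$$
The $L^2$-norms of $g^+$, $g^-$ and $g_0$ coincide, so the theorem follows from 1.1. ∎

**1.7 Remark.** For $F=\mathbb KP^m$, the fields $K+\operatorname{grad}f$ form the Lie algebra $\mathfrak{sl}_{m+1}(\mathbb K)$ of projective vector fields, and $K+P_f$ is their action on half-densities. Changing the sign of $f$ is the automorphism $A\mapsto-A^*$, which exchanges the action on points with the action on hyperplanes.

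Lemma 1.3 says that these two unitary representations are equivalent. That fact is known: $U$ is a normalized Knapp–Stein operator, or cosine transform [KS], [OP], and the commutator argument is in the spirit of [BOO]. Over a finite field, the same equivalence gives the familiar Sunada triples of points and hyperplanes, used for instance in [BT].

The new difficulty over $\mathbb K$ is that projective vector fields preserve no volume. The operator intertwined by $U$ therefore differs from the Laplacian by a potential. Admissibility makes this potential constant on the fibres and the same for both metrics.

## §2 Scalar curvature and Killing fields

In this section $(\kappa,\varphi)$ is admissible. We write $\Omega^\pm(V,W)$ for the vertical part of $[\hat V^\pm,\hat W^\pm]$.

**2.1 Lemma.** *On the tube,*
$$\operatorname{scal}(g^\pm)=\operatorname{scal}(h)+\operatorname{scal}(g_F)-\sum_i|\operatorname{Hess}\varphi_i|^2+\nu^2c-\tfrac12\sum_{i<j}|\Omega^\pm(e_i,e_j)|^2 .$$
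*In particular, only the last term depends on $\kappa$ or on the sign.*

*Proof.* For a Riemannian submersion, let $A$ and $T$ be O'Neill's tensors, and let $H$ be the trace of the second fundamental form of the fibres. The formula [Be, 9.37], written with the full divergence of $H$, reads
$$\operatorname{scal}=\operatorname{scal}_{\rm base}+\operatorname{scal}_{\rm fibre}-|A|^2-|T|^2+|H|^2+2\operatorname{div}H .$$
Here $|A|^2=\frac12\sum_{i<j}|\Omega^\pm(e_i,e_j)|^2$.

Since $\kappa_i$ is a Killing field, half the Lie derivative of the fibre metric along $\hat e_i^\pm$ is $\mp\operatorname{Hess}\varphi_i$. Thus $|T|^2=\sum_i|\operatorname{Hess}\varphi_i|^2$ and $H=\mp\nu Y^\pm$. Finally, $|H|^2=\nu^2c$, and $\operatorname{div}H=0$ by Lemma 1.5. ∎

**2.2 Proposition.** *Let $L_1,\dots,L_p$ be a basis of $\mathfrak k$. Let $W\subset B$ be a connected open set containing disjoint open balls $W_0,\dots,W_p$. Assume that*

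1. *$(W_0,h)$ has no nonzero Killing field;*
2. *on $W$ we have $\varphi=0$ and $\kappa=\sum_{j=1}^p\alpha_j\otimes L_j$, where $\alpha_j$ is a 1-form which is compactly supported in $W_j$ and is not closed.*

*Then the space of Killing fields of $(B\times F,g^\pm)$ has dimension at most that of the centre of $\mathfrak k$.*

*Proof.* Let $X$ be a Killing field. Over $W_0$ the metric is a product, so the slices $W_0\times\{x\}$ are totally geodesic. The component of $X$ tangent to such a slice is a Killing field of the slice, and hence zero. So $X$ is vertical over $W_0$.

Suppose $X$ is vertical over a neighbourhood of $b\in W$. Let $\gamma$ be a geodesic segment in $W$ starting at $b$, and let $\hat\gamma$ be a horizontal lift. Near the fibre over $b$, the flow of $X$ preserves each fibre, and therefore also the horizontal distribution. It maps $\hat\gamma$ to geodesics whose initial vectors are horizontal lifts of $\dot\gamma(0)$. These are again horizontal lifts of $\gamma$, so $X$ is vertical along $\hat\gamma$. As $W$ is connected, it follows that $X$ is vertical over all of $W$.

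Over $W$ we may thus regard $X$ as a function $W\to\mathfrak k$. For a vector field $V$ on $W$, the bracket $[\hat V,X]$ is vertical because $\hat V$ is projectable. It is also horizontal because the flow of $X$ preserves the horizontal distribution. Hence it vanishes, which means
$$dX=[\kappa,X].$$
On $W_j$, $j\ge1$, put $Z=[L_j,X]$. Then $dX=\alpha_jZ$ and $dZ=\alpha_j[L_j,Z]$. The second equation shows that $Z$ has constant norm with respect to an invariant inner product on $\mathfrak k$. Differentiating the first gives $0=d\alpha_j\otimes Z$. So $Z$ vanishes somewhere on $W_j$, and hence everywhere on $W_j$.

Consequently $dX=0$ on $W$, and the constant value of $X$ commutes with every $L_j$. A Killing field is determined by its restriction to an open set, and the proposition follows. ∎

The centre of $\mathfrak k$ is trivial for all model fibres except $S^3/\Gamma$ with $|\Gamma|\ge3$. In that case $\mathfrak k=\mathfrak u(2)$.

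## §3 Manifolds carrying isospectral metrics

**3.1 Notation.** Let $r(F)=3$ for $F$ of type (b). For $F$ of type (a), let $r(F)$ be the dimension of the space of traceless Hermitian $(m+1)\times(m+1)$ matrices over $\mathbb K$, with $\mathbb K=\mathbb R$ for the sphere. Thus
$$r(S^m)=r(\mathbb RP^m)=\tfrac12m(m+3)\ \ (m\ne3),\qquad r(\mathbb CP^m)=m(m+2),\qquad r(\mathbb HP^m)=m(2m+3).$$

The following local statement is proved in Section 4.

**3.2 Proposition.** *Let $F$ be a model fibre, let $d>r(F)$, and let $B\subset\mathbb R^d$ be the open unit ball. There are a metric $h$ on $\mathbb R^d$ and, for all large $t$, admissible pairs $(\kappa_t,\varphi)$ on $(B,h)$ whose metrics $g_t^\pm$ have the following properties.*

(i) *The numbers $s^\pm(t)=\inf_{B\times F}\operatorname{scal}(g_t^\pm)$ satisfy $s^\pm(t)\to-\infty$ and $s^+(t)-s^-(t)\to\infty$ as $t\to\infty$.*

(ii) *The hypotheses of Proposition 2.2 hold.*

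If the scalar curvatures of two metrics have different minima, then one of the metrics has an open subset which is isometric to no open subset of the other. Extrema of the scalar curvature were used for this purpose in [GGSWW].

**3.3 Theorem.** *Let $M$ be a compact connected manifold of dimension $n$ which satisfies one of the following conditions:*

1. *$n\ge7$ and $\mathrm{SU}(2)$ acts effectively on $M$;*
2. *$n\ge7$ and a compact connected simple Lie group of rank at least two acts nontrivially on $M$;*
3. *$n\ge7$ and $\mathrm{SO}(3)$ acts on $M$ with finite cyclic principal isotropy group;*
4. *$n\ge8$ and $\mathrm{SO}(3)$ acts on $M$ with two-dimensional principal orbits.*

*Then $M$ carries two isospectral metrics whose scalar curvatures have different minima, and whose isometry groups have dimension at most one. The isometry groups are finite in case (4), and in cases (1) and (3) if the action has a free orbit. The two metrics can be chosen equal to any given invariant metric outside an arbitrarily small neighbourhood of one principal orbit.*

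*Proof.* We first reduce to an action of $\mathrm{SU}(2)$ whose principal orbit is a model fibre.

In case (1), the principal isotropy group does not contain $-1$. Otherwise this central element would fix an open dense set, and so act trivially. A closed subgroup of $\mathrm{SU}(2)$ which does not contain $-1$ is cyclic of odd order.

In case (2), call the group $G$ and consider the homomorphism $\mathrm{SU}(2)\to G$ belonging to a long root $\alpha$. Since the root system is irreducible of rank at least two, some root $\beta$ has $\langle\beta,\alpha^\vee\rangle=1$. The image of $-1$ acts as $-1$ on the root space of $\beta$, so it is not central in $G$. The kernel of the $G$-action is central. Hence $\mathrm{SU}(2)$ acts effectively, and we are in case (1).

In cases (3) and (4) we let $\mathrm{SU}(2)$ act through $\mathrm{SO}(3)$.

In cases (1)–(3) the principal orbit is therefore $F=\mathrm{SU}(2)/\Gamma$ with $\Gamma$ finite cyclic. This is a model fibre of type (b), on which $\mathrm{SU}(2)$ acts through its standard action on $\mathbb C^2$, and $d:=n-3>3=r(F)$. In case (4) the principal orbit is $F=S^2$ or $\mathbb RP^2$, and $d:=n-2>5=r(F)$.

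By the slice theorem, a principal orbit in the interior has arbitrarily small neighbourhoods which are equivariantly diffeomorphic to $\mathbb R^d\times F$, with the trivial action on $\mathbb R^d$. Let $h$ and $B$ be as in Proposition 3.2. Using a cutoff function on $\mathbb R^d$, change the given invariant metric inside this neighbourhood to an invariant metric $g_0$ which equals $h+g_F$ on $B\times F$.

Let $V_j$ be the irreducible representation of $\mathrm{SU}(2)$ of dimension $j+1$. If $F$ is of type (b), then $\mathcal H_\ell$ is the $V_\ell$-isotypic component of $L^2(F)$. If $F$ is two-dimensional, then $\mathcal H_\ell$ is the $V_{2\ell}$-isotypic component. On the $V_j$-isotypic component of $L^2(M)$, define
$$\mathcal U=(-1)^{\lfloor j/2\rfloor}\ \text{ in the first case},\qquad \mathcal U=(-1)^{\lfloor j/4\rfloor}\ \text{ in the second}.$$
The group acts by isometries on $H^1(M)$ and preserves $H^1_0(M)$. So the isotypic decomposition is orthogonal in $H^1(M)$ as well as in $L^2(M)$, and it is compatible with $H^1_0(M)$. It is also compatible with restriction to the invariant set $B\times F$. Thus $\mathcal U$ is an extension of $U$.

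By Theorem 1.6, the metrics $g_t^+$ and $g_t^-$ are isospectral. Outside the tube their scalar curvature does not depend on $t$. By 3.2(i), its minima over $M$ are $s^+(t)\ne s^-(t)$ for large $t$.

The isometry groups are compact, and Proposition 2.2 bounds their dimension by that of the centre of $\mathfrak k$. This centre is trivial if $F$ is $S^2$, $\mathbb RP^2$, $S^3$ or $\mathbb RP^3$, and is one-dimensional otherwise. ∎

**3.4 Theorem.** *Let $F$ be $S^m$, $\mathbb RP^m$, $\mathbb CP^m$ or $\mathbb HP^m$, with $m\ge2$. Let $M\to X$ be a fibre bundle with fibre $F$ and structure group $\operatorname{Isom}(F)$, over a compact connected manifold with $\dim X>r(F)$. Then $M$ carries two isospectral metrics whose scalar curvatures have different minima and whose isometry groups are finite.*

*Proof.* Put $d=\dim X$. Identify an open subset of the interior of $X$ with $\mathbb R^d$, and trivialize the bundle over it. Choose a metric on $X$ which equals the metric $h$ of Proposition 3.2 on $B$, and a connection which is trivial over $B$. Let $g_0$ be the resulting submersion metric on $M$ with fibres $(F,g_F)$. Then $B\times F$ is an $F$-tube.

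Since $U$ commutes with $\operatorname{Isom}(F)$, applying it in each fibre defines an orthogonal involution $\mathcal U$ of $L^2(M)$. As $U$ is continuous on $C^\infty(F)$, the operator $\mathcal U$ preserves smoothness. It also preserves the property of having support in the interior.

In any local trivialization, the horizontal lift of a vector field $V$ is $V$ minus a $\mathfrak k$-valued function on the base, and so it commutes with $\mathcal U$. Moreover, $U$ preserves $\int_F|\operatorname{grad}u|^2$. Hence $\mathcal U$ preserves the integral of $|du|^2_{g_0}$ over each fibre, and it is an extension of $U$.

We conclude as in the proof of Theorem 3.3, noting that $\mathfrak k$ has trivial centre. ∎

**3.5 Examples.** Theorem 3.4 applies to the sphere bundle of every real vector bundle of rank four over a compact manifold of dimension at least four, and of rank three over a compact manifold of dimension at least six. Theorem 3.3 applies to every principal $\mathrm{SU}(2)$- or $\mathrm{SO}(3)$-bundle of total dimension at least seven. It also applies to every homogeneous space of dimension at least seven of a compact simple Lie group.

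The only nontrivial $\mathrm{SO}(3)$-actions in dimension at least eight which Theorem 3.3 leaves out are those with finite noncyclic principal isotropy. Their orbits carry no nonzero harmonics of degree two.

## §4 The local construction

We now prove Proposition 3.2. Put $r=r(F)$.

**4.1 Lemma.** *There are $f_1,\dots,f_r\in\mathcal H_2$, Killing fields $K_1,\dots,K_r\in\mathfrak k$ and a number $w_0>0$ with the following properties.*

(i) *The function $\sum_af_a^2$ is constant.*

(ii) *At every point where $\sum_a|K_a|^2$ is maximal, $\sum_a\langle K_a,\operatorname{grad}f_a\rangle=w_0$.*

*Proof.* *Type (b).* Take the components of the Hopf map,
$$f_1=|z_1|^2-|z_2|^2,\qquad f_2=2\operatorname{Re}(z_1\bar z_2),\qquad f_3=2\operatorname{Im}(z_1\bar z_2).$$
Their squares add up to $1$ on $S^3$.

Let $x_0=(1,0)$ and $K_1=\operatorname{diag}(i,0)$. For $a=2,3$ choose $K_a\in\mathfrak{su}(2)$ with $K_ax_0=\operatorname{grad}f_a(x_0)$. All these data are invariant under the unit scalars, so they descend to $F$.

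The fields $K_2$ and $K_3$ have constant length, and $|K_1|^2=|z_1|^2$. Thus the maximum points form the orbit of $x_0$ under the unit scalars. Since $\operatorname{grad}f_1(x_0)=0$, the sum in (ii) equals $|\operatorname{grad}f_2(x_0)|^2+|\operatorname{grad}f_3(x_0)|^2=8$ there.

*Type (a).* The functions $x\mapsto x^*Sx$, with $S$ traceless Hermitian, form an $r$-dimensional subspace of $\mathcal H_2$ which is invariant under a transitive group of isometries. Let $f_1,\dots,f_r$ be an $L^2$-orthonormal basis of it. Then (i) holds.

Fix a unit vector $x_0\in\mathbb K^{m+1}$. For $v$ in the $\mathbb K$-orthogonal complement of $x_0$, the function belonging to $S=vx_0^*+x_0v^*$ has gradient $2v$ at $x_0$. So the vectors $v_a=\operatorname{grad}f_a(x_0)$ span this complement. As $m\ge2$, we may assume that $v_1$ and $v_2$ are linearly independent over $\mathbb K$.

For $a=1,2$, let $K_a$ be the Killing field of the skew-Hermitian matrix $v_ax_0^*-x_0v_a^*$. Put $K_a=0$ for $a>2$. At the point represented by a unit vector $x$ we have, for $a=1,2$,
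$$|K_a|^2\le|v_a|^2\,|x_0^*x|^2+|v_a^*x|^2\le|v_a|^2 .$$
Equality in the second step forces $x\in x_0\mathbb K+v_a\mathbb K$, and both inequalities are equalities at $x_0$. So the maximum of $\sum_a|K_a|^2$ is attained exactly for $x\in x_0\mathbb K$. There the sum in (ii) equals $|v_1|^2+|v_2|^2$. ∎

**4.2 Notation.**

(i) Put $s=d-r\ge1$. The torus $T^r$ embeds in $\mathbb R^{r+1}$ as a two-sided hypersurface. Hence $B$ contains a compact subset $Q=T^r\times D^s$, where $D^s$ is a closed ball, with coordinates $(\theta_1,\dots,\theta_r,y_1,\dots,y_s)$.

Choose an open ball $W\subset B\setminus Q$, and balls $W_0,\dots,W_p$ with disjoint closures in $W$. Choose $h$ equal to $\sum d\theta_a^2+\sum dy_j^2$ on $Q$, and such that $(W_0,h)$ has no nonzero Killing field. This is possible because a generic metric in dimension at least two has no local Killing fields; see, for example, [BCS]. Let $\kappa^W=\sum_j\alpha_j\otimes L_j$ be as in Proposition 2.2.

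(ii) Choose a smooth function $\chi$ with compact support in the interior of $D^s$ and with $\partial\chi/\partial y_1(0)=1$. Put
$$\varphi=\chi(y)\sum_{a=1}^rf_a\,d\theta_a .$$

(iii) Let $\zeta:[0,\infty)\to[0,1]$ be smooth, nonincreasing and compactly supported, with $\zeta(0)=1$. Put
$$\rho(\tau)=(1+\tau^2)^{-1/4}\,\zeta\big(\varepsilon\log(1+\tau^2)\big).$$
For small $\varepsilon>0$ we have $-1<\tau\rho'(\tau)\le0$. Also $\rho(0)=1$, and $0\le\rho(\tau)<1$ for $\tau>0$.

The differential of the map $\eta\mapsto\rho(|\eta|)\eta$ on $\mathbb R^d$ is symmetric, with eigenvalues $\rho$ and $\rho+\tau\rho'$ at $\tau=|\eta|$. So it is the identity at $\eta=0$, and it has operator norm less than $1$ elsewhere. Define a compactly supported map $k:\mathbb R^d\to\mathfrak k$ by
$$k(\eta)=\rho(|\eta|)\sum_{a=1}^r\eta_aK_a .$$

(iv) Use $b=(\theta,y)\in\mathbb R^d$ as coordinates near the point $(0,0)\in Q$. For large $t$ put
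$$\kappa_t=\kappa^W+t^{-2}\,k(t^3b)\,dy_1 .$$

*Proof of Proposition 3.2.* Outside $Q$ we have $\varphi=0$, so (A1) and (A2) hold there. On $Q$ we use the coordinate frame. Then $c=\chi^2\sum_af_a^2$, which gives (A1). The coefficients of $\varphi$ do not depend on $\theta$, and on each coordinate field either $\kappa_t$ or $\varphi$ vanishes. This gives (A2). Property (ii) holds by construction.

It remains to prove (i). By Lemma 2.1, the scalar curvature of $g_t^\pm$ is bounded independently of $t$ away from the support of $k(t^3b)$.

On that support write $\eta=t^3b$. There $\partial\chi/\partial y_1=1+O(t^{-3})$. The horizontal lifts of the coordinate fields are
$$\partial_{\theta_a}\mp\chi\operatorname{grad}f_a,\qquad\partial_{y_1}-t^{-2}k(\eta),\qquad\partial_{y_j}\quad(j\ge2).$$
Their brackets give
$$\Omega^\pm(\partial_{\theta_a},\partial_{y_1})=-t\,\partial_ak(\eta)\pm\operatorname{grad}f_a+O(t^{-2}),$$
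$$\Omega^\pm(\partial_{y_j},\partial_{y_1})=-t\,\partial_{r+j}k(\eta)\qquad(j\ge2).$$
The other components are independent of $t$. Lemma 2.1 therefore yields, uniformly,
$$\operatorname{scal}(g_t^\pm)=-\tfrac12t^2\,q(\eta,x)\pm t\,w(\eta,x)+O(1),\tag{2}$$
where $x\in F$ and
$$q(\eta,x)=\sum_{i\ne r+1}|\partial_ik(\eta)|_x^2,\qquad w(\eta,x)=\sum_{a=1}^r\langle\partial_ak(\eta),\operatorname{grad}f_a\rangle_x .$$

Let $q_0=\max_F\sum_a|K_a|^2$, which is positive. For fixed $x$, the map $\eta\mapsto k(\eta)_x$ is the composition of $\eta\mapsto\rho(|\eta|)\eta$ with the linear map $\eta\mapsto\sum_a\eta_aK_a(x)$. The latter has squared Hilbert–Schmidt norm $\sum_a|K_a(x)|^2$. By 4.2(iii), it follows that $q(\eta,x)<q_0$ for $\eta\ne0$.

At $\eta=0$ we have
$$q=\sum_a|K_a|^2,\qquad w=\sum_a\langle K_a,\operatorname{grad}f_a\rangle .$$
So $q_0$ is the maximum of $q$, and Lemma 4.1 shows that $w=w_0$ wherever this maximum is attained.

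The pair $(\eta,x)$ ranges over a compact set which does not depend on $t$. Given $\delta>0$, there is therefore $\delta'>0$ such that $q\le q_0-\delta'$ wherever $|w-w_0|\ge\delta$. For large $t$, such points cannot minimize (2). Hence
$$s^\pm(t)=-\tfrac12q_0t^2\pm w_0t+o(t).$$
Since $q_0>0$ and $w_0>0$, this proves (i). ∎

## §5 Standard and exotic spheres

**5.1 Corollary.** *Let $\Sigma$ be a homotopy sphere of dimension at least seven which bounds a parallelizable manifold; for example, any of the 28 oriented homotopy seven-spheres. Then $\Sigma$ carries two isospectral metrics which have finite isometry groups and are not locally isometric.*

*Proof.* In even dimensions $\Sigma$ is the standard sphere, on which $\mathrm{SU}(2)$ acts linearly with a free orbit. So Theorem 3.3(1) applies.

In odd dimensions, Brieskorn [Br] showed that $\Sigma$ is the intersection of a unit sphere with the zero set of a polynomial
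$$z_1^2+\dots+z_{2j-1}^2+z_{2j}^3+z_{2j+1}^{6l-1}\qquad\text{or}\qquad z_1^2+\dots+z_{2j+1}^2+z_{2j+2}^{2l+1},$$
where $j\ge2$. The group $\mathrm{SO}(3)$ acts on $(z_1,z_2,z_3)$, and the orbit of $(1,i,0,\dots,0)/\sqrt2\in\Sigma$ is free. So Theorem 3.3(3) applies. ∎

For Milnor's exotic spheres, which are $S^3$-bundles over $S^4$, the corollary also follows from Theorem 3.4.

**5.2 Corollary.** *Let $n\ge7$. On the sphere $S^n$ and on the ball $B^n$ there are pairs of isospectral metrics which have finite isometry groups, are not locally isometric, and equal the standard metric outside a ball of arbitrarily small radius.*

*Proof.* Let $\mathrm{SU}(2)$ act on $\mathbb C^2\oplus\mathbb R^{n-3}\supset S^n$, respectively on $\mathbb C^2\oplus\mathbb R^{n-4}\supset B^n$, through the first summand. The standard metric is invariant, and every ball about an interior fixed point contains free orbits. Apply Theorem 3.3(1) to one of these orbits. ∎

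## References

[AYY] J. An, J.-K. Yu, J. Yu, *On the dimension datum of a subgroup and its application to isospectral manifolds*, J. Differential Geom. 94 (2013), 59–85.

[BCS] R. Beig, P. Chruściel, R. Schoen, *KIDs are non-generic*, Ann. Henri Poincaré 6 (2005), 155–194.

[Be] A. Besse, *Einstein Manifolds*, Springer, 1987.

[BOO] T. Branson, G. Ólafsson, B. Ørsted, *Spectrum generating operators and intertwining operators for representations induced from a maximal parabolic subgroup*, J. Funct. Anal. 135 (1996), 163–205.

[Br] E. Brieskorn, *Beispiele zur Differentialtopologie von Singularitäten*, Invent. Math. 2 (1966), 1–14.

[BT] R. Brooks, R. Tse, *Isospectral surfaces of small genus*, Nagoya Math. J. 107 (1987), 13–24.

[Go] C. Gordon, *Isospectral deformations of metrics on spheres*, Invent. Math. 145 (2001), 317–331.

[GGSWW] C. Gordon, R. Gornet, D. Schueth, D. Webb, E. Wilson, *Isospectral deformations of closed Riemannian manifolds with different scalar curvature*, Ann. Inst. Fourier 48 (1998), 593–607.

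[KS] A. Knapp, E. Stein, *Intertwining operators for semisimple groups*, Ann. of Math. 93 (1971), 489–578.

[MR] G. Mårdby, J. Rowlett, *112 years of listening to Riemannian manifolds*, arXiv:2406.18369.

[OP] G. Ólafsson, A. Pasquale, *The $\mathrm{Cos}^\lambda$ and $\mathrm{Sin}^\lambda$ transforms as intertwining operators between generalized principal series representations of $\mathrm{SL}(n+1,\mathbb K)$*, Adv. Math. 229 (2012), 267–293.

[Sch1] D. Schueth, *Continuous families of isospectral metrics on simply connected manifolds*, Ann. of Math. 149 (1999), 287–308.

[Sch2] D. Schueth, *Isospectral metrics on five-dimensional spheres*, J. Differential Geom. 58 (2001), 87–111.

[Su] T. Sunada, *Riemannian coverings and isospectral manifolds*, Ann. of Math. 121 (1985), 169–186.

[Sut] C. Sutton, *Isospectral simply-connected homogeneous spaces and the spectral rigidity of group actions*, Comment. Math. Helv. 77 (2002), 701–717.

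[Sz] Z. I. Szabó, *Isospectral pairs of metrics on balls, spheres, and other manifolds with different local geometries*, Ann. of Math. 154 (2001), 437–475.

[Ta] S. Tanno, *Eigenvalues of the Laplacian of Riemannian manifolds*, Tôhoku Math. J. 25 (1973), 391–403.
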